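\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pO}{\partial\Omega}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\textbf{The Sharp $L^p$ Ranges for General Elliptic Homogenization Problems in Lipschitz Domains}}
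\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study the $L^p$ Dirichlet, regularity and Neumann problems for elliptic systems with lower order terms and rapidly oscillating periodic coefficients in a bounded Lipschitz domain of $\R^d$. For each exponent and each domain, we reduce the uniform nontangential maximal function estimates to estimates for the homogenized system and the frozen systems. The reduction needs neither symmetry nor smallness of the lower order terms. For symmetric leading coefficients it solves the Dirichlet problem for finite $p$ with $2\le p\le\frac{2(d-1)}{d-3}$, and the other two problems in the dual range. We prove that these ranges are sharp by constructing explicit singular solutions of symmetric constant coefficient systems in a circular cone. In particular, the Agmon--Miranda maximum principle fails for such systems in Lipschitz domains when $d\ge4$. In $C^1$ domains we solve all three problems for every $1<p<\infty$, without symmetry.

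\noindent\textbf{Key words:} Elliptic homogenization; Lipschitz domains; layer potential; maximum principle.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Kenig and Shen \cite{KS2} obtained uniform $L^2$ estimates in Lipschitz domains for the symmetric periodic systems $-\dv(A(x/\e)\nabla)$. Xu, Zhao and Zhou \cite{XZZ} extended them to the operators
\[
\cL_\e=-\dv\big[A(x/\e)\nabla+V(x/\e)\big]+B(x/\e)\nabla+c(x/\e)+\lambda I .
\]
They assume that $A$ is symmetric, that all coefficients are periodic, that $A,V,B$ are H\"older continuous and that $\lambda$ is large. For the Dirichlet problem they also need $\|V-B\|_\infty$ to be small. In this paper we remove that smallness condition, weaken the other hypotheses, and find the optimal range of exponents.

\subsection{Basic assumptions}

Let $d\ge3$ and $m\ge1$, and let $\Omega\subset\R^d$ be a bounded Lipschitz domain with connected boundary. Solutions take values in $\R^m$, and $\lambda\in\R$. The coefficients $A=(a_{ij}^{\alpha\beta})$, $V$, $B$, $c$ are real and measurable, and satisfy:
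\begin{itemize}
\item the ellipticity condition
\begin{equation}\label{a1}
A(y)\xi\cdot\xi\ge\mu|\xi|^2,\qquad |A(y)|\le\mu^{-1}\qquad(y\in\R^d,\ \xi\in\R^{md});
\end{equation}
\item the periodicity and regularity condition, with $0<\tau<1$,
\begin{equation}\label{a2}
A(y+z)=A(y)\quad(z\in\mathbb Z^d),\qquad [A]_{\tau}:=[A]_{C^{0,\tau}(\R^d)}\le\kappa;
\end{equation}
\item the boundedness condition $\|V\|_\infty+\|B\|_\infty+\|c\|_\infty\le\kappa$;
\item the energy condition: $\cL_\e:\bH\to\bH'$ is invertible and
\begin{equation}\label{a3}
\|\cL_\e^{-1}\|_{\bH'\to\bH}\le\Lambda\qquad(0<\e\le1).
\end{equation}
\end{itemize}
Here $\bH=H^1_0(\Omega)$ for the Dirichlet and regularity problems, and $\bH=H^1(\Omega)$ for the Neumann problem. Condition \eqref{a3} follows from coercivity when $\lambda$ is large, as in \cite{XZZ}. \emph{For the regularity and Neumann problems we also assume that $V$ satisfies \eqref{a2}.} We never assume that $B$ or $c$ is periodic or continuous.

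We write $L_b=-\dv(b\nabla)$, and $\widehat A$ for the homogenized matrix. The adjoint of $A$ is $A^*=(a_{ji}^{\beta\alpha})$. The norms of $L^p(\pO)$ and $W^{1,p}(\pO)$ are $\|\cdot\|_p$ and $\|\cdot\|_{1,p}$, and $(u)^*$ is the nontangential maximal function. Throughout, $1<p<\infty$.

\begin{definition}
The operator $L_b$ satisfies $(D)_p$, $(R)_p$ or $(N)_p$ if every $u\in H^1(\Omega)$ with $L_bu=0$ obeys, respectively,
\[
\|(u)^*\|_p\le C\|u\|_p,\qquad \|(\nabla u)^*\|_p\le C\|u\|_{1,p},\qquad \|(\nabla u)^*\|_p\le C\|n\cdot b\nabla u\|_p,
\]
whenever the right-hand side is finite.
\end{definition}

By density, it is enough to check these estimates for Lipschitz traces or bounded conormal derivatives.

\begin{definition}
The $L^p$ Dirichlet problem for $\cL_\e$ is \emph{uniformly well posed} if, for $0<\e\le1$ and $f\in L^p(\pO)$, there is exactly one solution of $\cL_\e u=0$ with $(u)^*\in L^p$ and nontangential limit $f$, and $\|(u)^*\|_p\le C\|f\|_p$.

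For the regularity problem we prescribe $u=f\in W^{1,p}(\pO)$. For the Neumann problem we prescribe $n\cdot[A(x/\e)\nabla u+V(x/\e)u]=g\in L^p(\pO)$. In these two cases we require a unique solution with $(\nabla u)^*\in L^p$, the existence of nontangential limits of $\nabla u$, and the bound of $\|(\nabla u)^*\|_p+\|(u)^*\|_p$ by $C\|f\|_{1,p}$ or $C\|g\|_p$. The constant $C$ may depend only on $A,\kappa,\tau,\lambda,\Lambda,p$ and $\Omega$.
\end{definition}

\subsection{Main results}

\begin{thm}[a criterion]\label{T1}
Let $X\in\{R,N\}$. The following are equivalent.
\begin{itemize}
\item[\rm(i)] $L_M$ satisfies $(X)_p$ in $\Omega$ for $M=\widehat A$ and for each constant matrix $M=A(y)$, $y\in\R^d$.
\item[\rm(ii)] The operators $-\dv(A(y+x/\e)\nabla)$ satisfy $(X)_p$ in $\Omega$ with one constant for all $y\in\R^d$ and $0<\e<\infty$.
\end{itemize}
The set of such $p$ is open. For each of them, the corresponding $L^p$ problem for $\cL_\e$ is uniformly well posed. If {\rm(i)} holds for $A^*$ with $X=R$ and exponent $p'=p/(p-1)$, then the $L^p$ Dirichlet problem for $\cL_\e$ is uniformly well posed.
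\end{thm}

\begin{thm}[Lipschitz domains]\label{T2}
Let $A=A^*$ and $p_d=\frac{2(d-1)}{d+1}$. There is $\eta=\eta(A,\Omega)>0$ such that the $L^p$ regularity and Neumann problems for $\cL_\e$ are uniformly well posed for
\[
\max\{1,p_d-\eta\}<p<2+\eta .
\]
The Dirichlet problem is uniformly well posed in the dual range. This range contains $2\le p<\infty$ if $d=3$, and $2\le p\le\frac{2(d-1)}{d-3}$ if $d\ge4$. For $p=2$ its solution also satisfies
\begin{equation}\label{sq}
\int_\Omega|\nabla u|^2\operatorname{dist}(x,\pO)\,dx\le C\|f\|_2^2 .
\end{equation}
\end{thm}

The endpoint $2$ is sharp already for the Laplacian in wedges \cite{K}. The next theorem shows that the other endpoint is sharp too.

\begin{thm}[sharpness]\label{T3}
Let $m\ge d\ge4$ and $\Omega_0=\{(x',x_d):x_d>-|x'|,\ |x|<1\}$. For every $p>\frac{2(d-1)}{d-3}$ there are constant symmetric matrices $M_1,M_2$, each satisfying \eqref{a1} for some $\mu>0$, such that in $\Omega_0$:
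\begin{itemize}
\item $L_{M_1}$ satisfies neither $(D)_p$ nor $(R)_{p'}$;
\item $L_{M_2}$ does not satisfy $(N)_{p'}$.
\end{itemize}
Moreover, $L_{M_1}u=0$ has an unbounded solution $u\in H^1(\Omega_0)$ whose trace is the restriction of a function in $C^\infty(\R^d)$.
\end{thm}

\begin{thm}[$C^1$ domains]\label{T4}
If $\Omega$ is a $C^1$ domain, then all three problems for $\cL_\e$ are uniformly well posed for every $1<p<\infty$. No symmetry is needed.
\end{thm}

\subsection{Earlier work and informal summary}

For symmetric systems with constant coefficients, the ranges in Theorem \ref{T2} are due to Dahlberg and Kenig \cite{DK} for $d=3$ and to Shen \cite{S1,S2} for $d\ge4$. We use their results. The exponent $\frac{2(d-1)}{d-3}$ was known to be sharp for $\Delta^\ell$ when $4\le d\le2\ell+1$; see \cite{PV,S1}. To our knowledge, its sharpness for symmetric second order systems was open. Unbounded solutions in cones were known for equations with complex, non-self-adjoint coefficients \cite{MNP}.

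For periodic systems without lower order terms, the ranges in Theorem \ref{T2} were announced in the introduction of \cite{KS2}. We do not know of a published proof. Extrapolation results for the Dirichlet problem are in \cite{S5,DLP}, and $C^{1,\alpha}$ domains are treated in \cite{AL1,KLS2}. The scalar symmetric case without lower order terms is well understood. Kenig and Shen \cite{KS1} found the sharp range in Lipschitz domains. Shen and Zhuge \cite{SZ} recently proved large-scale estimates for measurable coefficients, and obtained all $p$ in $C^1$ domains. Their proof uses harmonic measure. For systems, the $C^1$ case is left open in \cite{XZZ}; an approach for elasticity is indicated in \cite[Remark 7.5]{S3}.

Our proof of Theorem \ref{T1} has three steps.

Step 1. A nontangential estimate for $\widehat A$ implies a weighted $W^{1,p}$ estimate. We transfer the latter to the periodic operator at scales above $\e$, with the same exponent and weight. It then controls the error of the two-scale expansion. The use of this expansion for boundary layer estimates comes from \cite{S3}, and weighted $L^2$ estimates were transferred by another method in \cite{S6}.

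Step 2. Below the scale $\e$ we freeze the coefficients in the kernels, following an idea of \cite{MT,KS2}.

Step 3. The lower order terms gain integrability uniformly in $\e$. A finite iteration therefore reduces them to \eqref{a3}.

Theorem \ref{T3} is independent of these steps. Its systems are squares of a symmetric hyperbolic operator, made elliptic by a small perturbation.

\begin{remark}
Three points are not settled here. First, for the Dirichlet problem we prove only that the criterion is sufficient. Its hypothesis is natural, since the $L^p$ Dirichlet and $L^{p'}$ regularity problems are equivalent for symmetric constant systems \cite{KiS}. Second, Theorem \ref{T3} concerns the class of all symmetric systems. It does not give the optimal range for $2\le m<d$ or for elastostatics. Third, we do not treat $p=\infty$ when $d=3$.
\end{remark}

\subsection{Outline of the paper}

Section 2 collects the basic tools. Section 3 treats constant coefficients and proves Theorem \ref{T3}. Section 4 handles the small scales. Section 5 handles the large scales and the lower order terms, and proves the other theorems.

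\section{Preliminaries}

\subsection{Notation}

Put $\delta(x)=\operatorname{dist}(x,\pO)$ for $x\in\R^d$, $D(x,r)=B(x,r)\cap\Omega$ and $\Delta(x,r)=B(x,r)\cap\pO$. Let $\mathrm M_\partial$ be the Hardy--Littlewood maximal operator on $\pO$. Functions on $\Omega$, including gradients, are extended by zero when averaged over balls. Define
\[
\cM F(P)=\sup_{r>0}\fint_{B(P,r)}|F|\quad(P\in\pO),\qquad Ih(x)=\int_{\R^d}\frac{|h(y)|\,dy}{|x-y|^{d-1}} .
\]
We write $\cM_\rho$ and $\cM^\rho$ when the supremum is restricted to $r\le\rho$ and to $r\ge\rho$. Let
\[
S_t=\{x\in\Omega:t<\delta(x)\le2t\},\qquad [F]_{p,t}=t^{-1/p}\|F\|_{L^p(S_t)}.
\]
Set $r^*=\frac{dr}{d-r}$ and $2_*=\frac{2d}{d+2}$. The exponent $q$ is always given by
\[
\frac1q=\frac1d+\frac{d-1}{dp},\qquad\text{so that}\qquad q^*=\frac{dp}{d-1}.
\]
We use the standard inequalities
\begin{gather}
\|\cM F\|_p+\|F\|_{L^{q^*}(\Omega)}+\sup_t[F]_{p,t}\le C\|(F)^*\|_p,\label{nt}\\
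\|\cM(Ih)\|_p+\|Ih\|_p+\|Ih\|_{L^{q^*}}\le C\|h\|_{L^q},\qquad \|\cM u\|_p+\|u\|_p\le C\|u\|_{W^{1,q}(\Omega)} .\label{riesz}
\end{gather}
The second line follows from Adams' trace inequality \cite{AH} and the pointwise bound $\cM(Ih)\le C\,Ih$. Traces satisfy $\|\nabla_{\tan}w\|_p\le C\|\cM\nabla w\|_p$, and $\|n\cdot J\|_p\le C\|\cM J\|_p$ if $\dv J\in L^1(\Omega)$.

Let $\cN^p$ be the Banach space of those $F$ with $\cM F\in L^p$ that have, at almost every $P\in\pO$, a limit $F(P)$ in the sense $r^{-d}\int_{D(P,r)}|F-F(P)|\to0$. It contains every $F$ that has nontangential limits and satisfies $(F)^*\in L^p$.

We treat $X=R$ and $X=N$ together. For $X=R$, the \emph{datum} $\gamma$ of a solution is its trace, and we put $\cY_p=W^{1,p}(\pO)$, $|\gamma|_\circ=|\gamma|+|\nabla_{\tan}\gamma|$ and $\bH=H_0^1$. For $X=N$, the datum is the conormal derivative, and we put $\cY_p=L^p(\pO)$, $|\gamma|_\circ=|\gamma|$ and $\bH=H^1$. A \emph{weak solution} belongs to $H^1(\Omega)$.

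From now on $a(x)=A(y_0+x/\e)$, where $y_0\in\R^d$ and $0<\e<\infty$. No constant depends on $y_0$ or $\e$. Constant elliptic matrices are a special case. For an elliptic $b$, we write $\cT_bF=\nabla w$, where $w$ is the decaying solution of $L_bw=\dv F$ in $\R^d$.

\subsection{Known estimates}

The first lemma is Meyers' estimate. It follows from the Caccioppoli and Sobolev--Poincar\'e inequalities and Gehring's lemma; see \cite{Gi}.

\begin{lemma}\label{meyers}
Let $b$ be measurable and satisfy \eqref{a1}, and let $0<r\le10$. Suppose $u\in H^1(D(x,2r))$ solves $L_bu=\dv F$, with $u=\gamma$ or $n\cdot(b\nabla u+F)=\gamma$ on $\Delta(x,2r)$. Then, for some $\bar q>2$,
\[
\Big(\fint_{B(x,r)}|\nabla u|^{\bar q}\Big)^{1/\bar q}\le C\fint_{B(x,2r)}|\nabla u|+C\sup_{D(x,2r)}|F|+C\sup_{\Delta(x,2r)}|\gamma|_\circ .
\]
\end{lemma}

\begin{lemma}\label{AL}
Let $\Gamma$ be the fundamental solution of $L_a$.
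\begin{itemize}
\item[\rm(a)] If $L_au=0$ in $B=B(x,r)$, then $|u(x)|+r|\nabla u(x)|\le C\fint_B|u|$ and $|\nabla u(x)|\le C\fint_B|\nabla u|$.
\item[\rm(b)] $|\nabla_x^j\nabla_y^k\Gamma(x,y)|\le C|x-y|^{2-d-j-k}$ for $j,k\in\{0,1\}$.
\item[\rm(c)] $\cT_a$ is bounded on $L^r(\R^d)$ for $1<r<\infty$.
\item[\rm(d)] $\big\|\big(\int_{\pO}\nabla_y\Gamma(\cdot,y)g(y)\,dS\big)^*\big\|_p\le C\|g\|_p$.
\end{itemize}
\end{lemma}

Parts (a)--(c) are due to Avellaneda and Lin \cite{AL1,AL2}. By (b), the maximal function in (d) is bounded by $C\mathrm M_\partial g$ plus the maximal truncated singular integral. The latter is bounded on $L^p$ by \cite[Theorem 3.1]{KS2}. None of this requires symmetry.

\begin{lemma}[duality]\label{dual}
If $L_{a^*}$ satisfies $(R)_{p'}$, then $L_a$ satisfies $(D)_p$.
\end{lemma}

\begin{proof}
Let $u$ be a weak solution with Lipschitz trace $f$. Given a Lipschitz $\phi$, let $v$ solve $L_{a^*}v=0$ with trace $\phi$. Then
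\[
|\langle n\cdot a\nabla u,\phi\rangle|=\Big|\int_{\pO}f\cdot(n\cdot a^*\nabla v)\Big|\le C\|f\|_p\|\phi\|_{1,p'} .
\]
By the Hahn--Banach theorem this functional equals $\int_{\pO}(g_0\phi+g_1\nabla_{\tan}\phi)$, with $\|g_0\|_p+\|g_1\|_p\le C\|f\|_p$. Green's formula now gives $u=\int_{\pO}(\Gamma g_0+\nabla_y\Gamma\,g_2)$ with $\|g_2\|_p\le C\|f\|_p$. Apply Lemma \ref{AL}(b),(d).
\end{proof}

\subsection{Source terms}

Let $\Phi(x)=x/(|S^{d-1}||x|^d)$. Then $h=\dv(\Phi*h)$, and $v=\Phi*\nabla v$ for compactly supported $v$. Fix $1<r_1<\frac d{d-1}$, so that $\Phi\in L^{r_1}+L^2$.

Let $b$ be elliptic, let $W$ be a bounded tensor, and suppose both are H\"older continuous. We say that $(b,W)$ has \emph{property (K)} on $\mathcal B\subset\R^d$ if $\cT_b$ is bounded on $L^{r_1}+L^2$ and
\[
\big|\cT_b\big(W\Phi(\cdot-y)\big)(x)\big|\le C|x-y|^{1-d}\qquad(y\in\mathcal B),
\]
and the same holds with constant tensors in place of $W$. Let $h,\mathbf v$ be bounded and compactly supported in $\mathcal B$, and let $v=\Phi*\mathbf v$. By superposition, the solution of $L_bw=h+\dv(Wv)$ in $\R^d$ then satisfies
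\begin{equation}\label{K}
|\nabla w|\le C\,I(|h|+|\mathbf v|).
\end{equation}

\begin{lemma}\label{Kper}
If $W_0$ is bounded and satisfies \eqref{a2}, and $W(x)=W_0(y_0+x/\e)$, then $(a,W)$ has property (K) on $\R^d$.
\end{lemma}

\begin{proof}
Let $r=|x-y|$. Cut $\Phi(\cdot-y)$ smoothly into a part supported in $B(x,r/2)$ and a part vanishing in $B(x,r/4)$. By Lemma \ref{AL}(b), the second part contributes $O(r^{1-d})$. So it suffices to show $|\cT_a(W\phi)(x)|\le C$ when $\phi$ is supported in $B(x,r)$ and $|\nabla^k\phi|\le r^{-k}$ for $k\le2$.

If $F$ is supported in $B(x,r)$ and $\ell=\min\{r,\e\}$, then
\begin{equation}\label{log}
|\cT_aF(x)|\le C\|F\|_\infty\log(2r/\ell)+C\ell^\tau[F]_\tau .
\end{equation}
Indeed, cut $F$ at distance $\ell$ from $x$. Use the energy and Schauder estimates for the near part, and Lemma \ref{AL}(b) for the rest. This settles the case $r\le\e$.

For $r>\e$, let $\chi_0\in C^{1,\tau}$ be a periodic solution of $\dv(A\nabla\chi_0+W_0)=0$. Evaluate $\chi_0$ and $\nabla\chi_0$ at $y_0+x/\e$. If $L_aw=\dv(W\phi)$, then
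\[
L_a(w-\e\chi_0\phi)=(a\nabla\chi_0+W)\cdot\nabla\phi+\dv(\e a\chi_0\nabla\phi).
\]
The first term contributes $O(1)$ to the gradient at $x$, by Lemma \ref{AL}(b). The second contributes $O(\frac\e r\log\frac{2r}\e)$, by \eqref{log}. Finally $\nabla(\e\chi_0\phi)$ is bounded.
\end{proof}

Consider the following form, which is coercive on $\bH$:
\[
\mathrm B_b[u,\phi]=\int_\Omega b\nabla u\cdot\nabla\phi+\int_{\pO}u\cdot\int_{\pO}\phi .
\]
Define $\cG(h,v)\in\bH$ by $\mathrm B_b[\cG(h,v),\phi]=\int_\Omega(h\cdot\phi-Wv\cdot\nabla\phi)$ for all $\phi\in\bH$.

\begin{lemma}\label{source}
Suppose that $L_b$ satisfies $(X)_p$, and that its weak solutions with datum in $\cY_p$ have gradients in $\cN^p$. Suppose that $(b,W)$ has property (K) on $\mathcal B$. Let $h,\mathbf v,v$ be as in \eqref{K}, and $u=\cG(h,v)$. Then $\nabla u\in\cN^p$ and
\begin{align}
\|\cM\nabla u\|_p&\le C\big(\|h\|_{L^q}+\|\mathbf v\|_{L^q}\big),\label{s1}\\
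\|u\|_{W^{1,r^*}(\Omega)}&\le C\big(\|h\|_{L^r}+\|\mathbf v\|_{L^r}\big)\quad\text{for $r$ between $q$ and $2_*$}.\label{s2}
\end{align}
Thus $\cG$ extends to such data by continuity.
\end{lemma}

\begin{proof}
Take $w$ as in \eqref{K}, with mean zero on $\Omega$. Its gradient is continuous. The function $w-u$ is a weak solution of $L_b(w-u)=0$. Its datum is $w$ if $X=R$, and $n\cdot(b\nabla w+Wv)+|\pO|^{-1}\int_\Omega h$ if $X=N$. By \eqref{K} and \eqref{riesz}, the $\cY_p$ norm of this datum is bounded by the right-hand side of \eqref{s1}. Now $(X)_p$, \eqref{nt} and \eqref{riesz} give \eqref{s1}, and also \eqref{s2} for $r=q$. For $r=2_*$, \eqref{s2} is the energy estimate. The Riesz--Thorin theorem gives the remaining exponents.
\end{proof}

\subsection{Correctors}

Let $\chi_k$ be the correctors of $A$. Let $\Psi_{jik}=-\Psi_{ijk}$ be the flux correctors, so that $a_{ik}+a_{ij}\partial_j\chi_k-\widehat a_{ik}=\partial_j\Psi_{jik}$ on the torus. Under \eqref{a2} the functions $\chi,\nabla\chi,\Psi$ are bounded; see \cite{S4}.

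\begin{lemma}\label{two}
Let $z\in H^1(\Omega)\cap H^2_{loc}(\Omega)$, and let $0\le\psi\le1$ be Lipschitz with compact support in $\Omega$. Put $Z=z+\e\chi_k(y_0+x/\e)\psi\partial_kz$. Then
\[
\int_\Omega a\nabla Z\cdot\nabla\phi=\int_\Omega(\widehat A\nabla z+E)\cdot\nabla\phi\qquad(\phi\in H^1(\Omega)),
\]
where
\[
|E|\le C(1-\psi)|\nabla z|+C\e|\nabla(\psi\nabla z)|,\qquad|\nabla Z|\le C|\nabla z|+C\e|\nabla(\psi\nabla z)| .
\]
\end{lemma}

\begin{proof}
Set $E_i=(1-\psi)(a_{ik}-\widehat a_{ik})\partial_kz+\e(a_{ij}\chi_k-\Psi_{jik})\partial_j(\psi\partial_kz)$. Then the $i$th component of $a\nabla Z-\widehat A\nabla z-E$ is $\partial_j(\e\Psi_{jik}\psi\partial_kz)$. This field has compact support and is divergence free.
\end{proof}

\section{Elliptic systems with constant coefficients}

\subsection{Layer potentials and weighted estimates}

Let $M$ be a constant elliptic matrix, with single and double layer potentials $\mathcal S$ and $\mathcal D$. For $(f,g)\in Z_p:=W^{1,p}(\pO)\times L^p(\pO)$, put $\mathcal P(f,g)=\mathcal Sg-\mathcal Df$. We recall three standard facts; see \cite{CMM,Gao,MT}.

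\begin{itemize}
\item Let $K$ be odd, homogeneous of degree $1-d$ and smooth away from $0$. Then $\int_{\pO}K(x-y)g(y)\,dS$ has nontangential limits. The $L^p$ norm of its nontangential maximal function is at most $C\|K\|_{C^k(S^{d-1})}\|g\|_p$, with $k=k(d)$. Expansion in spherical harmonics extends this to kernels $K_y(x-y)$ that depend boundedly and measurably on $y$.
\item $\nabla\mathcal P(f,g)$ is such an integral, with density $(\nabla_{\tan}f,g)$.
\item If $u$ is a weak solution with Cauchy data $(u,n\cdot M\nabla u)\in Z_p$, then $\mathcal P(u,n\cdot M\nabla u)=u1_\Omega$ off $\pO$.
\end{itemize}

\begin{lemma}\label{open}
If $L_M$ satisfies $(X)_p$, then it satisfies $(X)_{p_1}$ for all $p_1$ near $p$.
\end{lemma}

\begin{proof}
Let $\mathcal Cz$ be the interior Cauchy data of $\mathcal Pz$. The operator $\mathcal C$ is bounded on every $Z_p$. For $z\in Z_{\max\{p,2\}}$ the function $\mathcal Pz$ is a weak solution, so $\mathcal C^2z=\mathcal Cz$. By density $\mathcal C$ is a projection on $Z_p$. Hence the spaces $\mathcal CZ_p$ form a complex interpolation scale.

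Define $\pi(f,g)=f$ if $X=R$, and $\pi(f,g)=g+\fint_{\pO}f$ if $X=N$. By $(X)_p$ we have $\|z\|_{Z_p}\le C\|\pi z\|_{\cY_p}$ on $\mathcal CZ_{\max\{p,2\}}$, and therefore on $\mathcal CZ_p$. Also by $(X)_p$, the image $\pi(\mathcal CZ_p)$ contains every Lipschitz, respectively bounded, function. Thus $\pi:\mathcal CZ_p\to\cY_p$ is an isomorphism.

Invertibility on a complex interpolation scale is an open condition in the parameter, by \v Sne\u\i berg's theorem \cite{Sn}. So $\pi$ is an isomorphism for $p_1$ near $p$. The inverses agree because the spaces are nested. Consequently a weak solution with Lipschitz or bounded datum $\gamma$ has Cauchy data of size $C\|\gamma\|_{\cY_{p_1}}$ in $Z_{p_1}$, after subtracting a constant if $X=N$. Its representation by $\mathcal P$ gives $(X)_{p_1}$.
\end{proof}

For $F\in L^2(\Omega)$ write $T_aF=\nabla w$, where $w\in\bH$ and $\int_\Omega(a\nabla w+F)\cdot\nabla\phi=0$ for all $\phi\in\bH$. We shall use the next lemma first for constant $a$ and later for periodic $a$.

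\begin{lemma}\label{weight}
Suppose $L_a$ satisfies $(X)_{p_1}$ for all $p_1$ near $p$. Then there is $s\in(0,1)$ such that $T_a$ is bounded on $L^p(\Omega,\omega)$, where $\omega=\delta^{sp-1}$. By duality, $T_{a^*}$ is bounded on $L^{p'}(\Omega,\omega')$, where $\omega'=\omega^{1-p'}$.
\end{lemma}

\begin{proof}
Let $r,t$ be dyadic numbers, let $F$ be bounded and supported in $S_r$, and let $\nabla w_1=\cT_aF$. If $t\in\{r/2,r,2r\}$, Lemma \ref{AL}(c) gives $[\nabla w_1]_{p_1,t}\le C[F]_{p_1,r}$. Otherwise, for $x\in S_t$,
\[
|\nabla w_1(x)|\le Cr\int_{S_r}\frac{|F(y)|}{(\max\{r,t\}+|x-y|)^d}\,\frac{dy}r .
\]
The same bound holds on $\pO$ with $t=0$, and there it also holds for $|w_1|$. The measures $t^{-1}dx|_{S_t}$ and $dS$ give mass at most $C\rho^{d-1}$ to balls of radius $\rho$. Schur's test therefore yields
\[
\sup_t[\nabla w_1]_{p_1,t}+\|\nabla w_1\|_{p_1}+\|w_1\|_{p_1}\le C[F]_{p_1,r}.
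\]
Apply $(X)_{p_1}$ to $w_1-w$ and use \eqref{nt}. We obtain $[T_aF]_{p_1,t}\le C[F]_{p_1,r}$.

The energy estimate gives $[T_aF]_{2,t}\le C(r/t)^{1/2}[F]_{2,r}$. Choose $p_1$ near $p$ and $\theta\in(0,1)$ with $\frac1p=\frac{1-\theta}{p_1}+\frac\theta2$. Interpolation, together with the case $p_1=p$, gives
\[
[T_aF]_{p,t}\le C\min\{1,(r/t)^{\theta/2}\}[F]_{p,r}.
\]
Let $s=\theta/4$. For general $F$ we get $t^s[T_aF]_{p,t}\le C\sum_r\min\{r/t,t/r\}^s\,r^s[F]_{p,r}$. Young's inequality for sequences completes the proof.
\end{proof}

\subsection{Solvability in Lipschitz and $C^1$ domains}

\begin{prop}[\cite{Gao,DK,S1,S2}]\label{known}
If $M=M^*$, then $L_M$ satisfies $(R)_p$ and $(N)_p$ whenever $p_d\le p\le2$ and $p>1$.
\end{prop}

The case $p=2$ is in \cite{Gao}, the case $d=3$ in \cite{DK}, and the case $d\ge4$ in \cite{S1,S2}. These papers prove unique solvability with the nontangential estimate. For Lipschitz or bounded data, their solution is the $L^2$ solution, and hence the weak solution.

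The next result follows the localization method of \cite{FJR,HMT}. We include the argument to cover the Neumann problem without symmetry.

\begin{prop}\label{C1}
If $\Omega$ is a $C^1$ domain, then every constant elliptic $L_M$ satisfies $(R)_p$ and $(N)_p$ for all $1<p<\infty$.
\end{prop}

\begin{proof}
Let $T:L^p(\pO)\to\cY_p$ send $g$ to the interior datum of $\mathcal Sg$. In a half-space, the maps $g\mapsto\nabla_{\tan}\mathcal Sg$ and $g\mapsto n\cdot M\nabla\mathcal Sg$ are Fourier multipliers. Their symbols are smooth and homogeneous of degree zero.

These symbols are injective. Indeed, at a frequency $\xi\neq0$ the single layer has the form $e^{ix'\cdot\xi}v(x_d)$, where $v$ is continuous and decays exponentially. If its interior trace or conormal derivative vanishes, the energy identity and \eqref{a1} give $v=0$ for $x_d>0$. Then $v(0)=0$, and so $v=0$ for $x_d<0$ as well. The jump relation shows that the density is zero. By Mikhlin's theorem both maps are bounded below on $L^p$, uniformly in the direction of the half-space.

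On the graph of a function $\varphi$ with $\|\nabla\varphi\|_\infty\le\eta$, these operators differ from the flat ones by $O(\eta)$ in norm. To see this, view the difference $K(z',\eta t)-K(z',0)$, cut off to $|t|\le2|z'|$, as an odd homogeneous kernel of size $O(\eta)$ on the graph of $\varphi/\eta$. Now cover $\pO$ by graphs with small $\eta$ and use a Lipschitz partition of unity. Commutators with the cut-off functions are compact. Hence $T$ is bounded below modulo compact operators.

The operator $T$ depends continuously on $M$, and $M$ is joined to the Laplacian by a segment of elliptic matrices. For the Laplacian, $T$ is Fredholm of index zero \cite{FJR}. So $T$ is Fredholm of index zero for every $M$ and $p$. Since the spaces are nested and dense in one another, its kernel and cokernel do not depend on $p$.

For $p=2$, the energy identity shows that the kernel is zero if $X=R$. If $X=N$, it shows that $\mathcal Sg$ is constant in $\Omega$ for $g$ in the kernel, so the kernel has dimension at most $m$. Thus $T$ is onto if $X=R$, and onto the functions of mean zero if $X=N$. A Lipschitz or bounded datum $\gamma$ is therefore attained by $\mathcal Sg$, with $g\in L^2\cap L^p$ and $\|g\|_p\le C\|\gamma\|_{\cY_p}$. This function is the weak solution.
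\end{proof}

\subsection{Singular solutions in a cone}

Let $m=d\ge4$ and $r=|x'|$. Write $u=(u_0,\mathbf u)\in\R\times\R^{d-1}$, and set
\[
\mathbb Du=(\dv_{x'}\mathbf u,\nabla_{x'}u_0)=\sum_{j<d}J_j\partial_ju .
\]
The matrices $J_j$ are real and symmetric. For $\zeta=\beta+i\varrho$ with $\varrho>0$, define the symmetric matrix $M_\zeta$ by
\[
M_\zeta\nabla u\cdot\nabla u=|\partial_du+\beta\mathbb Du|^2+\varrho^2|\nabla_{x'}u|^2 .
\]
This form is positive definite, and $-L_{M_\zeta}=(\partial_d+\beta\mathbb D)^2+\varrho^2\Delta_{x'}$.

\begin{prop}\label{cone}
Let $\frac12<\nu<1$ and $\sigma=\nu+1-\frac d2$. There are $\zeta$ and a nonzero real analytic solution $u$ of $L_{M_\zeta}u=0$ in $\R^d\setminus\{x'=0,\ x_d\le0\}$ such that $u$ is homogeneous of degree $\sigma$, $|u|$ depends only on $(r,x_d)$, and $u=0$ on the cone $x_d=-r$.

For a suitable other choice of $\zeta$, the same holds with the boundary condition $n\cdot M_\zeta\nabla u=0$.
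\end{prop}

\begin{proof}
Step 1. A complex solution. For $x_d>0$ put
\[
U(x)=\frac1{|S^{d-3}|}\int_{S^{d-2}}(\zeta x_d-x'\cdot\xi)^\sigma\,(1,\xi)\,dS(\xi),
\]
with the principal branch. Each plane wave in this integral satisfies
\begin{equation}\label{first}
\partial_dU+\zeta\mathbb DU=0,\qquad\mathbb D^2U=\Delta_{x'}U .
\end{equation}
Since $(\beta-\zeta)^2+\varrho^2=0$, it follows that $L_{M_\zeta}U=0$. Let $\alpha=\frac{d-4}2$ and $e_\pm=\frac12(1,\pm x'/r)$. Then
\[
U=r^\sigma\big(F_+(z)e_++F_-(z)e_-\big),\qquad z=\zeta x_d/r,
\]
where
\[
F_\pm(z)=\int_{-1}^1(z-t)^\sigma(1\pm t)(1-t^2)^\alpha\,dt .
\]
With $w=z-1$, Euler's integral shows that $F_+$ and $F_-$ are positive multiples of
\[
w^\sigma{}_2F_1(-\sigma,\alpha+1;2\alpha+3;-2/w)\quad\text{and}\quad w^\sigma{}_2F_1(-\sigma,\alpha+2;2\alpha+3;-2/w).
\]
Their only finite singular points are $z=\pm1$. So they continue from the upper half-plane, through $(-1,1)$, to the simply connected set $\mathbb C\setminus((-\infty,-1]\cup[1,\infty))$. This set contains the line $\zeta\R$. Hence $U$ extends analytically to $\R^d\setminus\{x'=0,\ x_d\le0\}$, and still satisfies \eqref{first}.

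Step 2. Expansion at $z=1$. We have $\sigma+\alpha+1=\nu\notin\mathbb Z$. The connection formula for ${}_2F_1$ at infinity gives, for $|w|<2$ and $0<\arg w<2\pi$,
\begin{equation}\label{exp}
F_+=P_+(w)+w^\nu Q_+(w),\qquad F_-=P_-(w)+w^{\nu+1}Q_-(w).
\end{equation}
Here $P_\pm$ and $Q_\pm$ are power series with real coefficients. Let $w\downarrow0$ along the real axis in the integrals, and recall that $\sigma<0$. We find
\[
P_-(0)=F_-(1)>0,\qquad P_-'(0)=\sigma\int_{-1}^1(1-t)^{\nu-1}(1+t)^\alpha dt<0 .
\]
Also $F_+'(1+w)\to-\infty$, because $(1-t)^{\nu-2}$ is not integrable. Hence $Q_+(0)\neq0$.

Step 3. Choice of $\zeta$. Take $\zeta=-1-w$, with $w$ small and $\pi<\arg w<2\pi$. Then $0<\varrho\le|w|$, and $z=-\zeta=1+w$ on the cone $x_d=-r$. By \eqref{exp}, on the cone,
\begin{equation}\label{ratio}
F_+/F_-=c_0+c_1w^\nu+O(|w|),\qquad c_0,c_1\in\R,\quad c_1\ne0 .
\end{equation}
Because $\frac12<\nu<1$, the function $\sin(\nu\theta)$ changes sign at $\theta=\pi/\nu\in(\pi,2\pi)$. Fix $|w|$ small. The imaginary part of \eqref{ratio} then changes sign as $\arg w$ crosses a fixed neighbourhood of $\pi/\nu$. So the ratio is real for some $w$. For this $w$, the function $u=\operatorname{Im}(\overline{c}\,U)$ with $c=F_-(1+w)$ vanishes on the cone.

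Step 4. The conormal derivative. Let $J=\sum_{j<d}(x_j/r)J_j$, so that $Je_\pm=\pm e_\pm$. The vector $(x'/r,1)$ is normal to the cone, and the flux of $U$ in this direction is
\[
(I+\beta J)(\partial_d+\beta\mathbb D)U+\varrho^2\partial_rU .
\]
By \eqref{first}, $(\partial_d+\beta\mathbb D)U=i\varrho\,r^{\sigma-1}\sum_\pm F_\pm'e_\pm$. Also $\partial_rU=r^{\sigma-1}\sum_\pm(\sigma F_\pm-zF_\pm')e_\pm$. On the cone the flux therefore equals $i\varrho\,r^{\sigma-1}\sum_\pm G_\pm e_\pm$, where
\[
G_\pm=(1\pm\beta-i\varrho\zeta)F_\pm'-i\varrho\sigma F_\pm .
\]
Now $1+\beta-i\varrho\zeta=-w(1-i\varrho)$ and $1-\beta-i\varrho\zeta=2+O(|w|)$. Thus \eqref{exp} gives
\[
G_+=-\nu Q_+(0)w^\nu+O(|w|),\qquad G_-=2P_-'(0)+O(|w|^\nu).
\]
Since $2\nu>1$, the ratio $G_+/G_-$ also has the form \eqref{ratio}. It is therefore real for some $w$. For this $w$, the function $u=\operatorname{Im}(\overline c\,U)$ with $c=i\varrho G_-$ has zero conormal derivative on the cone.

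In both cases $c\neq0$, and we claim that $u\not\equiv0$. Otherwise $\overline c\,U$ is real. The imaginary part of the first equation in \eqref{first} then gives $\mathbb DU=0$, and so $\partial_dU=0$. This is impossible, since $U(0,x_d)$ is a nonzero multiple of $x_d^\sigma$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T3}.}
By adding uncoupled Laplace equations we may take $m=d$. As $\nu\downarrow\frac12$, we have $|\sigma|\uparrow\frac{d-3}2$. So we can choose $\nu$ with $p|\sigma|>d-1$. Let $u$ be given by Proposition \ref{cone}. Let $\varphi\in C_0^\infty(B(0,\frac12))$ equal $1$ near $0$, and put $z=\varphi u$. Then $z\in H^1(\Omega_0)$, because $\sigma>1-\frac d2$. The function $h=L_{M_\zeta}z$ vanishes near $0$ and extends from $\overline{\Omega_0}$ to a function in $C_0^\infty(\R^d)$.

In the Dirichlet case, $z=0$ on $\pO_0$. Hence $z-\Gamma*h$ is a weak solution with smooth trace. It is unbounded. By homogeneity and rotational symmetry, its nontangential maximal function is at least $c|P|^\sigma$ near $0$, so it is not in $L^p$. Thus $(D)_p$ fails. By Lemma \ref{dual}, $(R)_{p'}$ fails too.

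In the Neumann case, $\psi=n\cdot M_\zeta\nabla z$ is bounded. The Cauchy data of the nonzero analytic solution $u$ cannot both vanish on the cone. So $|z|=c|P|^\sigma$ on $\pO_0$ near $0$, with $c>0$. Suppose that $(N)_{p'}$ holds. Let $g$ be bounded with mean zero, and let $v$ be the weak solution with datum $g$ and mean zero. Then
\[
\Big|\int_{\pO_0}g\cdot z\Big|=\Big|\int_{\Omega_0}h\cdot v+\int_{\pO_0}\psi\cdot v\Big|\le C\|\nabla v\|_{L^1(\Omega_0)}\le C\|g\|_{p'} .
\]
This gives $z\in L^p(\pO_0)$, a contradiction. \qed

\section{Estimates in small scales}

\subsection{Freezing the coefficients}

\begin{lemma}\label{pert}
Let $M$ be constant and elliptic, and suppose $L_M$ satisfies $(X)_p$. There is $\eta_0>0$ with the following property. Let $P\in\pO$ and $\rho>0$. Let $b=M$ outside $B(P,\rho)$, and assume
\[
\eta:=\|b-M\|_\infty+\rho^\tau[b]_\tau\le\eta_0 .
\]
Then $L_b$ satisfies $(X)_p$, its weak solutions with datum in $\cY_p$ have gradients in $\cN^p$, and $(b,b)$ has property (K) on $B(P,2\rho)$. The constants do not depend on $b$, $P$ or $\rho$.
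\end{lemma}

\begin{proof}
Put $e=b-M$. Steps 1 and 2 are invariant under translation and dilation, so in them we take $P=0$ and $\rho=1$.

Step 1. For $0<\alpha<d$ define
\[
\|F\|_{y,\alpha}=\sup_{r>0}r^\alpha\big(\|F\|_{L^\infty(A_r)}+r^\tau[F]_{C^{0,\tau}(A_r)}\big),\qquad A_r=\{r\le|x-y|\le4r\}.
\]
The singular integral $\cT_M$ is bounded in this norm. To estimate it on $A_r$, apply the usual H\"older estimate to the part of $F$ near $A_r$, and the kernel bounds to the rest. It is also bounded on $L^{r_1}+L^2$. If $|y|\le2$, multiplication by $e$ has norm at most $C\eta$ in these spaces. For small $\eta_0$, the operator
\[
\cT_b=(I-\cT_Me)^{-1}\cT_M
\]
is therefore bounded on $L^{r_1}+L^2$, and in the norms $\|\cdot\|_{y,\alpha}$ with $\alpha=d-1$ and $\alpha=d-1-\tau$. The case $\alpha=d-1$ gives property (K).

Step 2. Let $v$ be a weak solution for $L_M$ with $(\nabla v)^*\in L^p$, and let $\nabla w=\cT_b(e1_\Omega\nabla v)$. We claim that $\nabla w$ has nontangential limits and that
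\begin{equation}\label{corr}
\|(\nabla w)^*\|_p\le C\eta\|(\nabla v)^*\|_p .
\end{equation}
By Section 3.1, $1_\Omega\nabla v=\int_{\pO}K(\cdot-y)\mathbf g(y)\,dS$, where $K$ is odd and homogeneous of degree $1-d$, and $\|\mathbf g\|_p\le C\|(\nabla v)^*\|_p$. Hence
\[
\nabla w(x)=\int_{\pO}k(x,y)\mathbf g(y)\,dS,\qquad k(\cdot,y)=\cT_b\big(eK(\cdot-y)\big).
\]

If $|y|>2$, then $eK(\cdot-y)$ is supported in $\overline{B(0,1)}$ and has H\"older norm $O(\eta|y|^{1-d})$. Step 1, used with all centres in $B(0,2)$, gives $|k(x,y)|\le C\eta|y|^{1-d}(1+|x|)^{1-d}$. This part of the integral satisfies \eqref{corr} by H\"older's inequality.

If $|y|\le2$, use the constant matrix $b(y)$ to define $K_y=\cT_{b(y)}(e(y)K)$. Its Fourier transform shows that $K_y$ is odd, homogeneous of degree $1-d$ and smooth away from $0$. Each of its derivatives is $O(\eta)$ on the unit sphere. Subtracting the equations for $k$ and $K_y$ gives
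\[
k(\cdot,y)-K_y(\cdot-y)=\cT_b\big[(b-b(y))(K+K_y)(\cdot-y)\big].
\]
The expression in brackets has norm $O(\eta)$ for both values of $\alpha$. Therefore
\[
|k(x,y)-K_y(x-y)|\le C\eta\min\{1,|x-y|^\tau\}|x-y|^{1-d}.
\]
The kernel $K_y(x-y)$ is covered by Section 3.1. The remainder is weakly singular, and $|x-y|\ge c|Q-y|$ when $x$ lies in the cone at $Q$. It is handled by Schur's test and dominated convergence. This proves the claim.

Step 3. Let $v$ have datum $\gamma$, and normalize $w$ to have mean zero on $\Omega$. Then $L_b(v+w)=0$ in $\Omega$. The datum of $v+w$ is $\gamma+\mathcal E\gamma$, where $\mathcal E\gamma=w$ if $X=R$, and $\mathcal E\gamma=n\cdot(b\nabla w+e\nabla v)$ if $X=N$. If $X=N$, all these data have mean zero.

By \eqref{corr}, $\mathcal E$ has norm $O(\eta)$ with respect to $\cY_p$. By the energy estimate, it has norm $O(\eta)$ on $H^{1/2}(\pO)$, respectively $H^{-1/2}(\pO)$. So the Neumann series for $(I+\mathcal E)^{-1}$ converges in both norms. Thus every weak solution for $L_b$ with datum in $\cY_p$ has the form $v+w$, up to a constant if $X=N$. The lemma follows.
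\end{proof}

\begin{corollary}\label{open2}
The set of pairs $(M,p)$ for which $L_M$ satisfies $(X)_p$ is open. Hence so is the set of $p$ for which Theorem \ref{T1}{\rm(i)} holds.
\end{corollary}

\begin{proof}
By Lemma \ref{open}, $L_M$ satisfies $(X)_{p_\pm}$ for some $p_-<p<p_+$. Apply Lemma \ref{pert} with $\rho$ large and $b$ constant on $\Omega$. It gives $(X)_{p_\pm}$ for all constant matrices near $M$. Interpolation gives the exponents in between. The last assertion follows because $A(\R^d)$ is compact.
\end{proof}

\subsection{The local estimate}

Assume now that $L_{A(y)}$ satisfies $(X)_p$ for every $y$. Fix a large constant $C_0=C_0(d,p,\Omega)$, and put
\[
\rho=\theta\min\{\e,1\},\qquad R=C_0\rho .
\]
By compactness, there are finitely many values $M_i$ of $A$ such that each $A(y)$ lies within $c\,\eta_0(M_i)$ of some $M_i$. Here $c$ is a small constant. Given $P\in\pO$, choose such an $M_i$ for $a(P)$. Let $\varphi$ be a cut-off function equal to $1$ on $B(P,R)$ and supported in $B(P,2R)$, and set
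\[
b_P=M_i+\varphi\,(a-M_i).
\]
Then $\|b_P-M_i\|_\infty+R^\tau[b_P]_\tau\le C|a(P)-M_i|+C(R/\e)^\tau$. We fix $\theta$ so small that Lemma \ref{pert} applies to every $b_P$, and that $R$ is small compared with the coordinate charts of $\pO$. Note that $b_P=a$ on $B(P,R)$.

\begin{lemma}\label{small}
Let $u$ be a weak solution of $L_au=0$ with datum $\gamma\in\cY_p$. Then $\nabla u\in\cN^p$ and
\[
\|\cM_\rho\nabla u\|_p\le C\|\gamma\|_{\cY_p}+C\|\cM^\rho\nabla u\|_p .
\]
\end{lemma}

\begin{proof}
Fix $P\in\pO$ and put $b=b_P$. We first localize the datum. If $X=R$, subtract the mean of $\gamma$ on $\Delta(P,2R)$ and multiply by $\varphi$. If $X=N$, multiply by $\varphi$ and add a constant on $\pO\setminus\Delta(P,R)$ to restore mean zero. Let $v$ be the weak solution for $L_b$ with the new datum. Lemma \ref{pert} gives
\[
\|\cM\nabla v\|_p\le C\big\||\gamma|_\circ\big\|_{L^p(\Delta(P,CR))}.
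\]
After subtracting a constant, $z=u-v$ solves $L_bz=0$ in $D(P,R)$ with zero datum on $\Delta(P,R)$.

Let $\phi$ be a cut-off function equal to $1$ on $B(P,t)$ and supported in $B(P,2t)$, where $\rho\le t\ll R$. Let $\bar z=0$ if $X=R$, and let $\bar z$ be the mean of $z$ on $D(P,2t)$ if $X=N$. Up to a constant,
\[
\phi(z-\bar z)=\cG(h,v_1),\qquad h=-b\nabla z\cdot\nabla\phi,\quad v_1=-(z-\bar z)\nabla\phi,\quad W=b .
\]
Here $z-\bar z$ is extended by reflection across the boundary, and $h$ by zero. By Poincar\'e's inequality,
\[
\|h\|_{L^r}+\|\nabla v_1\|_{L^r}\le Ct^{-1}\|\nabla z\|_{L^r(D(P,Ct))}.
\]
If $q>2$, apply \eqref{s2} finitely many times, on shrinking balls, to raise the exponent of $\nabla z$ from $2$ to $q$. The constant $C_0$ is chosen to leave room for these balls. Then, for any $q$, apply \eqref{s1} and Lemma \ref{meyers}. Since $\frac dq-1=\frac{d-1}p$, we get
\[
\|\cM_\rho\nabla z\|_{L^p(\Delta(P,\rho))}\le C\rho^{\frac{d-1}p}\fint_{B(P,R)}|\nabla z|\le C\|\cM^\rho\nabla u\|_{L^p(\Delta(P,\rho))}+C\|\cM\nabla v\|_p .
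\]
Sum the $p$th powers over a cover of $\pO$ with bounded overlap. The boundary limits of $\nabla v$ and $\nabla z$ come from Lemmas \ref{pert} and \ref{source}.
\end{proof}

\section{$L^p$ boundary value problems in full scales}

\subsection{Estimates in large scales}

In this subsection we assume only that $L_{\widehat A}$ satisfies $(X)_p$. Lemmas \ref{open} and \ref{weight} provide $s\in(0,1)$ and the weights $\omega=\delta^{sp-1}$ and $\omega'$. Note that $\omega$ is an $A_p$ weight on $\R^d$. For $F$ on $\Omega$ and $0<R\le5$, put
\[
\av{F}_R(x)=\Big(\fint_{B(x,R)}|F|^2\Big)^{1/2},\quad \|F\|_{(R)}=\|\av F_R\|_{L^p(\R^d,\omega)},\quad\|F\|_{(R)}'=\|\av F_R\|_{L^{p'}(\R^d,\omega')} .
\]
Decompose $\R^d$ into cubes of side $R$ and use the $A_p$ condition. This shows that the two norms are dual to each other up to constants. It also shows that multiplying $R$ by a fixed factor gives equivalent norms.

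For $r\ge R$ and $P\in\pO$, the $A_p$ condition gives
\[
\Big(\fint_{B(P,r)}|F|\Big)^p\le Cr^{1-d-sp}\int_{B(P,2r)}\av F_R^p\,\omega .
\]
Integrating in $P$ and summing over dyadic $r\ge R$, we obtain
\begin{equation}\label{emb}
\|\cM^RF\|_p\le CR^{-s}\|F\|_{(R)} .
\end{equation}

We state the next two propositions for $\e\le1$. For $\e>1$ they follow from the energy estimate, with $1$ in place of $\e$ in the norms.

\begin{prop}[transference]\label{transfer}
For $F\in L^2(\Omega)$ we have $\|T_aF\|_{(\e)}\le C\|F\|_{(\e)}$.
\end{prop}

\begin{proof}
Let $\nabla w=T_aF$ and $R=k\e$, where $k\ge16$ will be fixed later. We may assume $R\le1$, since otherwise the norms are equivalent to the $L^2$ norm. Put $\sigma_0=\frac12-\frac1{\bar q}$. Let $0<\vartheta<\frac1{16}$, let $\varphi$ be an even mollifier supported in $B(0,\vartheta^2R)$, and set $G=1_\Omega\,\varphi*(1_\Omega\nabla w)$.

Step 1. We claim that, at every $x\in\R^d$,
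\begin{equation}\label{cacc}
\av{\nabla w}_R\le C\vartheta^{\sigma_0}\av{\nabla w}_{2R}+C\av G_{2R}+C\av F_{2R},
\end{equation}
with $C$ independent of $\vartheta$.

Write $\nabla w=\nabla w'+T_a(F1_{B(x,2R)})$. Use the energy estimate for the second term, and Lemma \ref{meyers} and H\"older's inequality for the first. This bounds the contribution of $\{\delta<4\vartheta R\}$ by the right-hand side of \eqref{cacc}.

Cover the rest of $D(x,R)$ by balls $B$ of radius $\vartheta R$, centred in that set, whose triples have bounded overlap. We have $\|w-\varphi*w\|_{L^2(2B)}\le\vartheta^2R\|\nabla w\|_{L^2(3B)}$. Caccioppoli's inequality for $w$ and Poincar\'e's inequality for $\varphi*w$ then give
\[
\|\nabla w\|_{L^2(B)}\le C\vartheta\|\nabla w\|_{L^2(3B)}+C\|G\|_{L^2(2B)}+C\|F\|_{L^2(2B)} .
\]
This proves \eqref{cacc}. The norm $\|\nabla w\|_{(R)}$ is finite. So we can fix $\vartheta$, independently of $k$, such that
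\begin{equation}\label{abs}
\|\nabla w\|_{(R)}\le C\|G\|_{(R)}+C\|F\|_{(R)} .
\end{equation}

Step 2. We estimate $G$ by duality. Let $\|H_0\|_{(R)}'\le1$ and $H=\varphi*(1_\Omega H_0)$. Then $|H|+R|\nabla H|\le C\av{H_0}_R$. Let $z\in\bH$ solve
\[
\int_\Omega\widehat A^*\nabla z\cdot\nabla\phi=\int_\Omega H\cdot\nabla\phi\qquad(\phi\in\bH).
\]
Put $\Theta(x)=\fint_{B(x,4R)}|\nabla z|+\av{H_0}_{5R}(x)$. Lemma \ref{weight} and the $A_p$ condition give $\|\Theta\|_{L^{p'}(\omega')}\le C$. Lemma \ref{meyers} gives
\[
\Big(\fint_{B(x,2R)}|\nabla z|^{\bar q}\Big)^{1/\bar q}\le C\Theta(x).
\]

Let $\ell=\sqrt{\e R}$. Take $\psi=0$ where $\delta\le2\ell$ and $\psi=1$ where $\delta\ge3\ell$, with $|\nabla\psi|\le C/\ell$. H\"older's inequality and the interior $H^2$ estimate on balls of radius $\ell$ give
\[
\av{(1-\psi)\nabla z}_R\le C(\ell/R)^{\sigma_0}\Theta,\qquad\av{\nabla(\psi\nabla z)}_R\le C\Theta/\ell .
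\]
Apply Lemma \ref{two} to $A^*$, whose homogenized matrix is $\widehat A^*$. It produces $Z\in\bH$ and $E$ with $\av{\nabla Z}_R\le C\Theta$ and $\av E_R\le Ck^{-\sigma_0/2}\Theta$. Therefore
\begin{align*}
\int_\Omega G\cdot H_0=\int_\Omega\widehat A^*\nabla z\cdot\nabla w&=\int_\Omega a^*\nabla Z\cdot\nabla w-\int_\Omega E\cdot\nabla w\\
&=-\int_\Omega F\cdot\nabla Z-\int_\Omega E\cdot\nabla w .
\end{align*}
It follows that $\|G\|_{(R)}\le C\|F\|_{(R)}+Ck^{-\sigma_0/2}\|\nabla w\|_{(R)}$. Insert this in \eqref{abs} and fix $k$ large. Finally, $\|\cdot\|_{(k\e)}$ and $\|\cdot\|_{(\e)}$ are equivalent.
\end{proof}

\begin{prop}\label{large}
Let $u$ be a weak solution of $L_au=0$ with datum $\gamma$. Put $\gamma^\sharp(P)=\sup_{\Delta(P,\e)}|\gamma|_\circ$. Then $\|\cM^\e\nabla u\|_p\le C\|\gamma^\sharp\|_p$.
\end{prop}

\begin{proof}
Let $u_0$ be the weak solution for $L_{\widehat A}$ with the same datum. The function $\Theta=\cM\nabla u_0+\mathrm M_\partial\gamma^\sharp$ satisfies $\|\Theta\|_p\le C\|\gamma^\sharp\|_p$. Apply Lemma \ref{two} to $z=u_0$, with $\psi=0$ where $\delta\le\e$ and $\psi=1$ where $\delta\ge2\e$. Then $\nabla u=\nabla Z+T_aE$.

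Use interior estimates for $u_0$ on the support of $\psi$, and Lemma \ref{meyers} in the boundary layer. They give
\[
\av{\nabla Z}_\e(x)+\frac{\delta(x)+\e}\e\av E_\e(x)\le C\Theta(P)\qquad\text{if }|x-P|\le2(\delta(x)+\e).
\]
Average over these $P$ and apply Fubini's theorem. We obtain $\cM^\e\nabla Z\le C\mathrm M_\partial\Theta$. Since $0<s<1$, we also obtain
\[
\|E\|_{(\e)}^p\le C\|\Theta\|_p^p\int_0^\infty\Big(\frac\e{t+\e}\Big)^pt^{sp-1}dt\le C\e^{sp}\|\Theta\|_p^p .
\]
Proposition \ref{transfer} and \eqref{emb} now give $\|\cM^\e T_aE\|_p\le C\|\Theta\|_p$.
\end{proof}

\subsection{The leading operator}

\begin{prop}\label{lead}
Assume Theorem \ref{T1}{\rm(i)}. Then $L_a$ satisfies $(X)_p$ uniformly, and its weak solutions with datum in $\cY_p$ have gradients in $\cN^p$.
\end{prop}

\begin{proof}
Let $u$ be such a solution, with datum $\gamma$. Take $\rho$ and $b_P$ from Section 4.2. By Lemmas \ref{small} and \ref{AL}(a), it suffices to prove
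\begin{equation}\label{goal}
\|\cM^\rho\nabla u\|_p\le C\|\gamma\|_{\cY_p}.
\end{equation}
Since $\rho$ is comparable to $\min\{\e,1\}$, Section 5.1 applies at the scale $\rho$. We must remove the oscillation of $\gamma$ below this scale.

Let $\{P_j\}$ be a maximal $\rho$-separated subset of $\pO$. Let $\{\psi_j\}$ be a Lipschitz partition of unity on $\pO$, with $\psi_j$ supported in $\Delta_j=\Delta(P_j,2\rho)$, $|\nabla\psi_j|\le C/\rho$ and $\int\psi_j\approx\rho^{d-1}$. Set
\[
c_j=\frac{\int\psi_j\gamma}{\int\psi_j},\qquad\gamma_j=\psi_j(\gamma-c_j),\qquad\gamma_0=\sum_jc_j\psi_j .
\]
Each $\gamma_j$ has mean zero. With Poincar\'e's inequality when $X=R$, we have
\[
\|\gamma_0^\sharp\|_p^p+\sum_j\|\gamma_j\|_{\cY_p}^p\le C\|\gamma\|_{\cY_p}^p .
\]
The solution $u^0$ with datum $\gamma_0$ satisfies \eqref{goal}, by Proposition \ref{large}.

Let $v_j$ be the weak solution for $L_{b_{P_j}}$ with datum $\gamma_j$. If $X=N$, let it have mean zero on $D(P_j,\rho)$. Put $\beta_j=\rho^{(1-d)/p}\|\gamma_j\|_{\cY_p}$. Lemma \ref{pert} and Poincar\'e's inequality give
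\[
\fint_{B(P_j,5\rho)}\big(|\nabla v_j|+\rho^{-1}|v_j|\big)\le C\beta_j .
\]
Take $\varphi_j=1$ on $B(P_j,3\rho)$, supported in $B(P_j,4\rho)$. The datum $\gamma_j$ vanishes near the support of $\nabla\varphi_j$. By Lemma \ref{meyers}, the $L^2$ norm of $|\nabla v_j|+\rho^{-1}|v_j|$ on that support is at most $C\beta_j\rho^{d/2}$. The function $U=\sum_j\varphi_jv_j$ satisfies \eqref{goal}, because $\cM^\rho\nabla U\le C\mathrm M_\partial(\sum_j\beta_j1_{\Delta_j})$.

It remains to treat $w=u-u^0-U$, which belongs to $\bH$. For $\phi\in\bH$ we have $\int a\nabla w\cdot\nabla\phi=-\sum_j\ell_j(\phi)$, where
\begin{align*}
\ell_j(\phi)&=\int_\Omega a\nabla(\varphi_jv_j)\cdot\nabla\phi-\int_{\pO}\gamma_j\cdot\phi\\
&=\int_\Omega a(v_j\otimes\nabla\varphi_j)\cdot\nabla\phi-\int_\Omega a\nabla v_j\cdot(\phi\otimes\nabla\varphi_j).
\end{align*}
If $X=N$, the first line shows that $\ell_j$ vanishes on constants. In both cases, the second line and Poincar\'e's inequality give
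\[
|\ell_j(\phi)|\le C\beta_j\rho^{d/2}\|\nabla\phi\|_{L^2(D(P_j,C\rho))}.
\]
So $\ell_j(\phi)=\int F_j\cdot\nabla\phi$, where $F_j$ is supported in $D(P_j,C\rho)$ and $\|F_j\|_{L^2}\le C\beta_j\rho^{d/2}$. Hence $\nabla w=T_aF$ with $F=\sum_jF_j$, and
\[
\|F\|_{(\rho)}^p\le C\rho^{d+sp-1}\sum_j\beta_j^p\le C\rho^{sp}\|\gamma\|_{\cY_p}^p .
\]
Proposition \ref{transfer} and \eqref{emb} give \eqref{goal} for $w$.
\end{proof}

By density, Proposition \ref{lead} solves the problem for $L_a$ with any datum in $\cY_p$, of mean zero if $X=N$. Combined with Lemma \ref{dual}, it also solves the Dirichlet problem with any $f\in L^p$ under the last hypothesis of Theorem \ref{T1}. The Dirichlet solution lies in $\cN^p$ and has limit $f$, since $H^1$ functions converge to their traces in the sense defining $\cN^p$.

\begin{lemma}[uniqueness]\label{uniq}
Let $L_au=0$ in $\Omega$.
\begin{itemize}
\item[\rm(a)] Assume Theorem \ref{T1}{\rm(i)}. If $(\nabla u)^*\in L^p$ and $u$ has zero datum, then $\nabla u=0$.
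\item[\rm(b)] Assume that $L_{a^*}$ satisfies $(R)_{p'}$. If $(u)^*\in L^p$ and $u$ has zero nontangential limits, then $u=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Corollary \ref{open2} and Proposition \ref{lead}, Lemma \ref{weight} applies to $a$. Given $H\in C_0^\infty(\Omega)$, let $\nabla z=-T_{a^*}H$. Then $z\in W^{1,p'}(\Omega,\omega')$, while $u\in W^{1,p}(\Omega,\omega)$ by \eqref{nt}. Local translation and mollification approximate both functions in these norms by smooth functions, compactly supported in $\Omega$ if $X=R$. The convergence is dominated by the maximal function, since $\omega\in A_p$. Hence each function may be used as a test function for the other, and
\[
\int_\Omega H\cdot\nabla u=\int_\Omega a\nabla u\cdot\nabla z=0 .
\]

(b) Let $h\in C_0^\infty(\Omega)$, and let $z\in H_0^1$ solve $L_{a^*}z=h$. Subtracting the whole-space potential of $h$, we see that $(\nabla z)^*\in L^{p'}$. Hence $[\nabla z]_{p',t}+t^{-1}[z]_{p',t}\le C$. Let $\psi=0$ where $\delta\le t$ and $\psi=1$ where $\delta\ge2t$. Test the equation for $z$ with $\psi u$, and the equation for $u$ with $\psi z$. For small $t$ this gives
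\[
\Big|\int_\Omega h\cdot u\Big|\le\frac Ct\int_{S_t}\big(|u||\nabla z|+|\nabla u||z|\big)\le C\big([u]_{p,t}+t[\nabla u]_{p,t}\big).
\]
The right-hand side tends to zero, by Lemma \ref{AL}(a) and dominated convergence.
\end{proof}

\subsection{The lower order terms}

Now $y_0=0$ and $\e\le1$. We abbreviate $V(x/\e)$ to $V$, and put
\[
h(u)=-B(x/\e)\nabla u-(c(x/\e)+\lambda I)u .
\]
The equation $\cL_\e u=0$ becomes $L_au=h(u)+\dv(Vu)$.

\begin{lemma}[interior estimates; compare \cite{X}]\label{int}
Let $\cL_\e u=0$ in $B=B(x,r)\subset\Omega$. For every $t<\infty$,
\[
|u(x)|+r\Big(\fint_{B/2}|\nabla u|^t\Big)^{1/t}\le C\fint_B|u| .
\]
If $V$ satisfies \eqref{a2}, then also $|\nabla u(x)|\le C\fint_B(|\nabla u|+|u|)$.
\end{lemma}

\begin{proof}
Multiply $u$ by a cut-off function $\varphi$. Lemma \ref{AL}(b),(c) and Sobolev's inequality raise the exponent of $|u|+r|\nabla u|$ from $t$ to $t^*$ on a smaller ball. Start from Caccioppoli's inequality and repeat this finitely many times. This gives the first estimate with an $L^2$ average on the right.

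For the second, let $\bar u$ be the mean of $u$ on $B$. Then $\varphi(u-\bar u)$ solves an equation with right-hand side
\[
h_1+\dv(V\varphi u)-\dv\big(a(u-\bar u)\nabla\varphi\big),\qquad |h_1|\le Cr^{-1}(|\nabla u|+|u|).
\]
Lemma \ref{Kper} and \eqref{K} bound $|\nabla u(x)|$ by the $L^t$ average of $|\nabla u|+|u|$, for $t>d$. In both estimates, the usual iteration over balls lowers the exponent on the right to $1$.
\end{proof}

For fixed $\e$, interior H\"older estimates hold for $u$, and for $\nabla u$ if $V$ satisfies \eqref{a2}. They show that, for solutions, the limits in the definition of $\cN^p$ are nontangential limits.

\begin{lemma}\label{iter}
Let $r_0\in\{2_*,2\}$. Let $Y_r$ be Banach spaces that decrease continuously as $r$ increases, with $\bH\subset Y_2$. Suppose that a linear operator $\cK$ is bounded from $Y_r$ to $Y_{r^*}$ for all $r$ between $q$ and $r_0$, and from $Y_{r_0}$ to $\bH$. If $I-\cK$ is invertible on $\bH$, then it is invertible on $Y_{q^*}$, with a bound depending only on the given bounds.
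\end{lemma}

\begin{proof}
Each application of $\cK$ lowers $1/r$ by $1/d$, as long as $r$ is in the stated range. So for some $k=k(d)$, the power $\cK^k$ maps $Y_{q^*}$ to $\bH$ and $\bH$ to $Y_{q^*}$. The inverse is
\[
\sum_{j<2k}\cK^j+\cK^k\big((I-\cK)|_{\bH}\big)^{-1}\cK^k .\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
Proposition \ref{lead} shows that (i) implies (ii), and Corollary \ref{open2} gives openness. Assume (ii), and fix a Lipschitz or bounded datum. As $\e\to0$, the gradients of the weak solutions converge weakly in $L^2$ to the gradient of the solution for $\widehat A$. As $\e\to\infty$, they converge to that for $A(y)$. The function $\cM F(P)$ is lower semicontinuous under weak convergence of $F$. Fatou's lemma and Lemma \ref{AL}(a) therefore give (i).

\smallskip
\emph{The regularity and Neumann problems.} By Proposition \ref{lead} and Lemma \ref{Kper}, Lemma \ref{source} applies with $b=a$ and $W=V$. Let $Y_r=W^{1,r}(\Omega)$, and let $\tilde u$ be a compactly supported Stein extension of $u$. Define
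\[
\cK u=\cG(1_\Omega h(u),\tilde u)+\bar u,
\]
where $\bar u=0$ if $X=R$, and $\bar u=\fint_{\pO}u$ if $X=N$. For $u,\phi\in\bH$ we have $\mathrm B_a[u-\cK u,\phi]=\langle\cL_\e u,\phi\rangle$. So \eqref{a3} makes $I-\cK$ uniformly invertible on $\bH$. By \eqref{s2}, Lemma \ref{iter} applies with $r_0=2_*$.

If $X=R$, let $u_1$ be the solution for $L_a$ with datum $\gamma$. If $X=N$, let $u_1$ be the solution with datum $\gamma-\fint_{\pO}\gamma$, normalized by $\int_{\pO}u_1=\fint_{\pO}\gamma$. Then
\[
\|u_1\|_{Y_{q^*}}+\|\cM\nabla u_1\|_p\le C\|\gamma\|_{\cY_p}.
\]
The function $u=(I-\cK)^{-1}u_1$ solves $\cL_\e u=0$ with datum $\gamma$, and it lies in $H^1_{loc}$ by local regularity. Since $u=u_1+\cK u$, estimates \eqref{s1} and \eqref{riesz} give $\nabla u\in\cN^p$ and
\[
\|\cM\nabla u\|_p+\|\cM u\|_p\le C\|\gamma\|_{\cY_p}.
\]
Lemma \ref{int} turns this into the nontangential estimate. The datum is attained nontangentially, since the limit of $\nabla u$ exists.

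For uniqueness, let $u$ have zero datum and $(\nabla u)^*\in L^p$. Then $u\in Y_{q^*}$. The function $u-\cK u$ is a solution for $L_a$ with zero datum, and $\cM\nabla(u-\cK u)\in L^p$. If $X=N$, its boundary mean is also zero. Lemmas \ref{AL}(a) and \ref{uniq}(a) give $u=\cK u$, and so $u=0$.

\smallskip
\emph{The Dirichlet problem.} Here $V$ is only bounded. The operator $L_{a^*}$ satisfies $(R)_{p'}$, and $L_a$ satisfies $(D)_p$. Apply \eqref{s2} to $a^*$ with exponent $p'$. The exponent that corresponds to $q$ is then $(q^*)'$. By transposition, the Dirichlet inverse $\cG_0$ of $L_a$ satisfies
\begin{equation}\label{d1}
\cG_0:W^{-1,r}(\Omega)\to L^{r^*}(\Omega)\qquad\text{for $r$ between $q$ and $2$}.
\end{equation}
For $F\in C_0^\infty(\Omega)$, the whole-space solution of $L_aw=\dv F$ satisfies $|w|\le C\,IF$. Subtract the solution with trace $w$, and use \eqref{riesz} and $(D)_p$. By density we obtain
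\begin{equation}\label{d2}
\|\cM(\cG_0\Xi)\|_p\le C\|\Xi\|_{W^{-1,q}(\Omega)},
\end{equation}
and $\cG_0\Xi$ belongs to $\cN^p$ with zero boundary limits.

Let $Y_r$ be the space with norm $\|u\|_{L^r}+\|\delta\nabla u\|_{L^r}$. The class $C_0^\infty(\Omega)$ is dense in it. By Hardy's inequality, $u\mapsto h(u)+\dv(Vu)$ maps $Y_r$ to $W^{-1,r}$. Put
\[
\cK u=\cG_0\big(h(u)+\dv(Vu)\big).
\]
This operator maps $Y_2$ to $H_0^1$, and $I-\cK=\cG_0\cL_\e$ is uniformly invertible on $H_0^1$.

We check that $\cK$ maps $Y_r$ to $Y_{r^*}$. On a Whitney ball $B$ of radius $t$, subtract the whole-space potentials of the sources restricted to $2B$. Lemma \ref{AL} gives
\[
t\|\nabla\cK u\|_{L^{r^*}(B)}\le C\|\cK u\|_{L^{r^*}(2B)}+Ct\|u\|_{L^{r^*}(2B)}+Ct\|h(u)\|_{L^r(2B)} .
\]
By Sobolev's inequality, the last two terms are at most $C\||u|+\delta|\nabla u|\|_{L^r(2B)}$. Sum over $B$ and use \eqref{d1}. Thus Lemma \ref{iter} applies with $r_0=2$.

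Given $f\in L^p(\pO)$, let $u_1$ be the solution for $L_a$. By \eqref{nt} and Lemma \ref{AL}(a), $\|u_1\|_{Y_{q^*}}\le C\|f\|_p$. Then $u=(I-\cK)^{-1}u_1$ solves $\cL_\e u=0$. Since $u=u_1+\cK u$, estimate \eqref{d2} and Lemma \ref{int} show that $u$ has nontangential limit $f$ and that $\|(u)^*\|_p\le C\|f\|_p$.

If $u$ is any solution with $(u)^*\in L^p$ and zero limits, then $u\in Y_{q^*}$ by Lemma \ref{int}. By \eqref{d2} and Lemma \ref{uniq}(b), $u-\cK u=0$. Hence $u=0$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T2}.}
The matrices $\widehat A$ and $A(y)$ are symmetric. So Proposition \ref{known} and Theorem \ref{T1} give the stated ranges.

For \eqref{sq}, write $u=u_1+\cK u$ as above. The symmetric operator $L_a$ satisfies $\int_\Omega|\nabla u_1|^2\delta\le C\|f\|_2^2$, by \cite[Theorem 2.1]{KLS1}. Since $q^*>2$ when $p=2$, we also have $\|\cK u\|_{H^1}\le C\|u\|_{Y_2}\le C\|f\|_2$. \qed

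\medskip
\noindent\textbf{Proof of Theorem \ref{T4}.}
Apply Proposition \ref{C1} to $\widehat A$, to each $A(y)$ and to their adjoints. Then use Theorem \ref{T1}. \qed

\end{document}
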